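# Generic irreducibility for unramified $\mathrm{GL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K/\mathbb Q_p$ be finite unramified and $n\geq2$, with $p$ large. Under multiplicity one and genericity assumptions, we prove that the Banach representations of $\mathrm{GL}_n(K)$ in the Hecke eigenspaces of completed cohomology are absolutely topologically irreducible on a Zariski dense open set, which contains almost all automorphic forms. The main ingredient is an exact formula for the characteristic cycle of the mod $p$ eigenspace. This formula also holds for all sufficiently generic semisimple local Galois representations.

## 1 Introduction

### 1.1 The main results

Fix $n\ge2$ and an unramified extension $K/\mathbb Q_p$ of degree $f$. Consider a definite unitary group over a totally real field which is isomorphic to $\mathrm{GL}_n(K)$ at a place $v\mid p$. Completing its automorphic forms at $v$ and localizing at an absolutely irreducible mod $p$ Galois representation $\bar r$ gives a Banach representation $\widehat S$ of $\mathrm{GL}_n(K)$, with an action of a Hecke algebra $\mathbb T$. The eigenspaces
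$$\Pi_x=\widehat S[\mathfrak m_x],\qquad x\in\operatorname{MaxSpec}\mathbb T[1/p],$$
are expected to realize a $p$-adic local Langlands correspondence. Patching [CEG+] extends them to a family over a power series ring $R$ over the framed deformation ring of $\bar\rho=\bar r|_{\mathrm{Gal}(\overline K/K)}$. The fibre at the closed point is the mod $p$ eigenspace $\pi$. We work in the minimal (multiplicity one) case; the precise hypotheses are in §1.3.

One expects $\Pi_x$ to be irreducible for general $x$. For $\mathrm{GL}_2(\mathbb Q_p)$ this is part of the correspondence ([BB], [Co], [Em]). For unramified $\mathrm{GL}_2(K)$ and generic $\bar\rho$, Breuil, Herzig, Hu, Morra and Schraen showed that $\pi$ is irreducible when $\bar\rho$ is [BHHMS1]. They later determined the graded module of $\pi^\vee$ and deduced that $\pi$ has finite length [BHHMS2]. Further finiteness results and dimension bounds for $\mathrm{GL}_2$ are in [Be], [Di], [DLLM], [So], [ZH]. We treat irreducibility in arbitrary rank.

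Put
$$d=f\,\frac{n(n-1)}2,\qquad b=f\,\frac{n(n+1)}2,$$
and assume $p>fn^2(n+1)$. Fix $\delta\ge n+7$, depending only on $n$ and large enough for the results quoted in §3.1. Let $\sigma=F(\lambda)$ be a Serre weight which is $\delta$-deep in the highest restricted alcove:
$$p(\operatorname{ht}\alpha-1)+\delta<\langle\lambda_j+\eta,\alpha^\vee\rangle<p\operatorname{ht}\alpha-\delta$$
for all positive roots $\alpha$ of $\mathrm{GL}_n$ and all $j\in\mathbb Z/f$, where $\eta=(n-1,\dots,0)$. Let $\mathcal C_\sigma$ be the corresponding component of the reduced Emerton–Gee stack.

We call $\bar\rho$ *generic* if it is a smooth point of such a $\mathcal C_\sigma$, and *very generic* if in addition it lies on no other component. Very generic points form a dense open substack of $\mathcal C_\sigma$. Every semisimple $\bar\rho$, irreducible or not, with sufficiently deep inertial weights is generic (Remark 3.2).

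**Theorem 1.1** (§5.3). *Assume that $\bar\rho$ is very generic. There is a dense open subset $\mathcal U\subset\operatorname{Spec}R$ with the following properties.*

1. *For every closed point $x$ of $\mathcal U[1/p]$, the representation $\Pi_x$ is absolutely topologically irreducible.*
2. *$\mathcal U\cap\operatorname{Spec}\mathbb T$ is dense in $\operatorname{Spec}\mathbb T$. Among the eigenforms in $\widehat S$ of a fixed weight and of level $1+p^m\mathrm M_n(\mathcal O_K)$ at $v$, counted with multiplicity, the proportion lying outside $\mathcal U$ is $O(p^{-m})$.*

So for almost every automorphic representation lifting $\bar r$, the whole eigenspace is an irreducible completion of the associated locally algebraic representation.

The proof rests on a result about $\pi$. Let $K_1=1+p\mathrm M_n(\mathcal O_K)$, and let $\mathfrak m$ be the maximal ideal of $\Lambda=\mathbb F[[K_1]]$. The spectrum of $\operatorname{gr}\Lambda$ is the space $\mathbb E$ of $f$-tuples $(X_j)$ of $n\times n$ matrices. Write $c_k=\operatorname{tr}\wedge^k$, and $X^{(p)}$ for the entrywise $p$-th power. Define $h_{j,k,l}$ by
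$$c_k\big(X_j+uX_{j-1}^{(p)}\big)=\sum_{l=0}^kh_{j,k,l}\,u^l .$$
Note that $h_{j,k,k}=h_{j-1,k,0}^p$. The polynomials with $l<k$ define a map $h:\mathbb E\to\mathbb A^b$. Let $\mathcal N$ be its scheme-theoretic zero fibre, and put
$$e_0=\prod_{0\le l<k\le n}\big(k+l(p-1)\big)^f .$$

**Theorem 1.2** (§4.5). *Assume that $\bar\rho$ is generic. Then $\pi^\vee$ is Cohen–Macaulay of dimension $d$ over $\Lambda$, and its characteristic cycle is exactly $[\mathcal N]$. In particular*
$$\dim_{\mathbb F}\pi[\mathfrak m^m]=e_0\,\frac{m^d}{d!}+O(m^{d-1}).$$

This is an analogue in any rank, at the level of cycles, of the description of the graded module in [BHHMS2]. For $\mathrm{GL}_2(\mathbb Q_p)$ it gives $e_0=2(p+1)$, twice the multiplicity of a principal series. The dimension statement is a preliminary step. The point of the theorem is that the coefficient of $[\mathcal N]$ is one.

For all generic $\bar\rho$ we obtain irreducibility up to smaller dimension, even after restriction to $K_1$.

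**Theorem 1.3** (§4.5). *Assume that $\bar\rho$ is generic. There is a ball of positive radius in $(\operatorname{Spf}R)^{\rm rig}$ such that, for $x$ in this ball and after any finite extension of scalars, every proper closed $K_1$-stable subspace of $\Pi_x$ has Gelfand–Kirillov dimension $<d$.*

We do not prove Theorem 1.1 for semisimple $\bar\rho$. Nor do we prove that $\pi$ is irreducible when $\bar\rho$ is, or that $\Pi_x$ depends only on the local Galois representation.

### 1.2 Sketch of the proofs

The centre of the enveloping algebra acts on the patched module through the Sen polynomial [DPS]. At suitable radii, the symbols of its generators are Frobenius powers of the $h_{j,k,l}$. Extracting equations from such symbols is the method of Sorgdrager [So], who treats a single Banach representation of $\mathrm{GL}_2(K)$. In a family one also has to control the growth of the Sen polynomial. A rough estimate shows that $\operatorname{gr}\pi^\vee$ is supported on $\mathcal N$.

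We then prove a nearly sharp estimate at the generic point of $\mathcal C_\sigma$, where the $(\varphi,\Gamma)$-module is triangular and $\sigma$ is the only Serre weight. It shows that the multiplicity of $\pi^\vee$ is less than $2e_0$.

Next we construct arcs $R\to\mathbf k[[t]]$ along which the support moves from $\mathcal N$ to an integral fibre of $h$. Every torsion-free subquotient along such an arc has as cycle an integer multiple of $[\mathcal N]$. Together with the upper bound, this gives Theorems 1.2 and 1.3. Finally, an exact functor turns the patched module into a family of finite-dimensional modules, for which absolute irreducibility is an open condition.

### 1.3 Notation and preliminaries

Let $\mathbb F$ be a sufficiently large finite field and $\mathcal O=W(\mathbb F)$. Put $G=\mathrm{GL}_n(K)$, $K_0=\mathrm{GL}_n(\mathcal O_K)$ and $K_m=1+p^m\mathrm M_n(\mathcal O_K)$.

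We fix a nonzero finitely generated $R[[K_0]]$-module $M$ with a compatible $R$-linear action of $G$, and write $M(V)=V\otimes_{\mathcal O[[K_0]]}M$. We assume the following.

* **(A1)** $M$ is finite projective over $S[[K_0]]$, for a local map $S\to R$ from a power series ring over $\mathcal O$ with $\dim S=\dim R-b$.
* **(A2)** $M(-)$ is a minimal weak patching functor [LLLM, Def. 6.2.1]. In particular, its value on a lattice in a type $\sigma(\tau)$ is a module over the corresponding potentially semistable quotient of $R$, of generic rank at most one.
* **(A3)** The centre of the enveloping algebra acts on $(R^{\rm rig}\widehat\otimes D(K_1))\otimes_{R[[K_1]]}M$ through the Sen polynomial of the universal deformation.

These hold for the patched module of [CEG+] when the deformation conditions at the places other than $v$ are formally smooth. For (A3), see [DPS, Thm. 9.27] and its proof, which is outlined in §1.3 there.

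For $x:R\to\mathcal O_E$ put $M_x=M\otimes_{R,x}\mathcal O_E$ and $\Pi_x=\operatorname{Hom}^{\rm cont}_{\mathcal O_E}(M_x,E)$. Put $\pi^\vee=M/\mathfrak m_RM$. The quotient $M_0$ of $M$ by the augmentation ideal of $S$ is dual to $\widehat S$, and $\mathbb T$ is the image of $R$ in $\operatorname{End}(M_0)$.

Let $\iota_j=\iota_0\circ\mathrm{Frob}^j$ be the embeddings $\mathcal O_K\to\mathcal O$. Choose a $\mathbb Z_p$-basis $(\omega_l)$ of $\mathcal O_K$, with dual basis $(\omega_l^\vee)$ for the trace form. Put $\mathsf X_{ii'l}=\exp(p\omega_lE_{ii'})-1\in\mathcal O[[K_1]]$. The coordinates on $\mathbb E$ are
$$(X_j)_{ii'}=\sum_l\iota_j(\omega_l^\vee)\operatorname{gr}\mathsf X_{ii'l}.$$

For a finitely generated $\Lambda$-module $N$ we set $\dim N=\dim\operatorname{gr}N$. If $\dim N\le d$, let $\mathcal Z(N)$ be the $d$-dimensional cycle of $\operatorname{gr}N$ and $e(N)$ its degree. Both are additive and independent of the good filtration. We use the same notation over extensions of $\mathbb F$.

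We freely use the duality theory of Auslander regular rings [Ve]. In particular, a Cohen–Macaulay module has no nonzero submodule of smaller dimension. The Gelfand–Kirillov dimension of a Banach representation is the dimension of the dual of its reduction. The letter $C$ denotes constants which may change from line to line.

## 2 The geometry of $h$

We determine the dimension of the zero fibre of $h$ and show that its general fibre is integral. We work over $\overline{\mathbb F}$.

### 2.1 The zero fibre

**Proposition 2.1.** *The scheme $\mathcal N$ has dimension $d$. Hence $h$ is flat, and $\mathcal N$ is a complete intersection of degree $e_0$.*

The second step of the proof adapts Laumon's isotropy argument for the global nilpotent cone [La].

*Proof.* Since $\dim\mathbb E=b+d$ and $h_{j,k,l}$ is homogeneous of degree $k+l(p-1)$, it suffices to show that $\dim\mathcal N\le d$.

**Step 1.** Give the entry $(i,i')$ of $X_j$ weight $i'-i$ if $i<i'$, and weight $(n+i'-i)/p$ otherwise. This entry has weight at least $i'-i$, with equality exactly when $i<i'$. The same entry of $X_{j-1}^{(p)}$ has weight at least $n+i'-i$, with equality exactly when $i\ge i'$.

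In each monomial of $c_k$ the numbers $i'-i$ add up to zero. So all terms of $h_{j,k,l}$ have weight at least $nl$. Those of weight $nl$ are obtained by keeping the strictly upper part of $X_j$ and the lower triangular part of $X_{j-1}^{(p)}$. Degenerating the cone $\mathcal N$, we get $\dim\mathcal N\le f\dim\mathcal V$, where
$$\mathcal V=\{(A^+,A^-):\ A^+\text{ strictly upper},\ A^-\text{ lower triangular},\ A^++uA^-\text{ nilpotent for all }u\}.$$
On $\mathcal V$ the matrix $A^-$ is nilpotent, hence strictly lower triangular.

**Step 2.** Let $L$ be the function field of a component of $\mathcal V$, and let $\phi=A^++uA^-$. Write $\phi=g\phi_0g^{-1}$ with $g\in\mathrm{GL}_n(L(u))$ and $\phi_0$ constant. We may assume that the flag $(\ker\phi_0^i)$ is standard; let $Q$ be its stabilizer. Consider
$$\theta=\operatorname{tr}(\phi\,dg\,g^{-1})\in\Omega_{L/\overline{\mathbb F}}\otimes_LL(u),\qquad du=0 .$$
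Since $g^{-1}\phi g$ lies in the nilradical of $\operatorname{Lie}Q$, the form $\theta$ depends only on the coset $gQ$. By properness of $\mathrm{GL}_n/Q$, this coset has a regular invertible representative near every point of $\mathbb P^1_L$. Hence $\theta=\theta_0+u\theta_\infty$.

Here $\theta_0=\operatorname{tr}(A^+dg_0\,g_0^{-1})$ for some $g_0\in\mathrm{GL}_n(L)$, and again it depends only on $g_0Q$. By the Bruhat decomposition we can take $g_0$ to be an upper triangular matrix times a permutation matrix. Thus $\theta_0=0$. The opposite Borel subgroup gives $\theta_\infty=0$.

Specialize $u$ to a general $u_0\in\overline{\mathbb F}^\times$ and differentiate $\operatorname{tr}(\phi_0g^{-1}dg)=0$. For all derivations $\partial,\partial'$ of $L$ we obtain
$$\operatorname{tr}\big(\phi_0[g^{-1}\partial g,g^{-1}\partial'g]\big)=0.$$
The entries of $\phi(u_0)$ generate $L$, so $\partial\mapsto g^{-1}\partial g$ is injective modulo the centralizer of $\phi_0$. Its image is isotropic in a symplectic space of dimension at most $n(n-1)$. Hence $\dim\mathcal V\le n(n-1)/2$. ∎

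### 2.2 The general fibre

**Proposition 2.2.** *There is a nonzero weighted homogeneous polynomial $\Xi$ on $\mathbb A^b$, defined over $\mathbb F$, such that $h^{-1}(c)$ is geometrically integral whenever $\Xi(c)\neq0$.*

*Proof.* We first show that $h$ is smooth outside codimension two. This is a form of Bolsinov's criterion [Bo].

Non-regular matrices have codimension three. For fixed $u\in\mathbb P^1$, the map $X\mapsto\phi_j(u)=X_j+uX_{j-1}^{(p)}$ is a surjective homomorphism of algebraic groups. So, outside a subset of $\mathbb E$ of codimension at least two, all the $\phi_j(u)$ are regular. At such a point we have an exact sequence on $\mathbb P^1$:
$$\mathrm M_n\otimes\mathcal O_{\mathbb P^1}(-1)\xrightarrow{\operatorname{ad}\phi_j}\mathrm M_n\otimes\mathcal O_{\mathbb P^1}\xrightarrow{(dc_k)}\bigoplus_{k=1}^n\mathcal O_{\mathbb P^1}(k-1)\to0 .$$
The image of the first map has no $H^1$, so the second map is onto on global sections. Since $dX^{(p)}=0$, this says that $dh$ is onto.

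Let $\mathbb A'$ be the spectrum of the integral closure of $\overline{\mathbb F}[h]$ in $\overline{\mathbb F}[X]$. It is a normal cone, finite over $\mathbb A^b$. The map $\mathbb E\to\mathbb A'$ is equidimensional, hence open. Its image is conical and contains the vertex, so it is surjective.

Every codimension one point of $\mathbb A'$ therefore lies below a point where $h$ is smooth. Thus $\mathbb A'\to\mathbb A^b$ is étale in codimension one, and étale by purity. It has only one point above the origin, so it is an isomorphism. The generic fibre of $h$ is therefore geometrically integral. We conclude by constructibility and homogeneity. ∎

## 3 The growth of the Sen polynomial

We prove two estimates for the Sen polynomial near $\mathcal C_\sigma$. From now on $\bar\rho$ is generic.

### 3.1 Preliminaries on Serre weights

Write the cyclotomic group as $\Gamma=\Delta\times\gamma^{\mathbb Z_p}$, with $\Delta$ finite and $\chi_{\rm cyc}(\gamma)=\exp(p)$. We have $\mathbb Z_p[[T]]^\Delta=\mathbb Z_p[[Y]]$, where $Y$ is $T^{p-1}$ times a unit. A $(\varphi,\Gamma)$-module with coefficients in an $\mathcal O$-algebra consists of $f$ modules permuted cyclically by $\varphi$. We often omit the corresponding index $j$.

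**Proposition 3.1.** *We can write $R=\mathcal O[[x_1,\dots,x_b,z_1,\dots,z_g]]$ so that the following hold. Here $\mathfrak q=(p,x_1,\dots,x_b)$, $B=R/\mathfrak q$, and $\mathbf k$ is an algebraic closure of $\operatorname{Frac}B$.*

1. *The universal $(\varphi,\Gamma)$-module modulo $\mathfrak q$ is the completion of a projective $(\varphi,\Gamma)$-module $D_B$ over $B((T))$. Over $\mathbf k((T))$ it is a successive extension of modules of rank one. These have $\Delta$-invariant bases in which $\varphi$ is given by $Y^{-k_{i,j}}$ times units of $\mathbf k[[Y]]$, where for $i<i'$*
$$p(i'-i-1)+\delta<k_{i,j}-k_{i',j}<p(i'-i)-\delta .$$
2. *The length of $M(\mathbb F[K_0/K_1])_{\mathfrak q}$ is at most $(n!)^fp^d$.*
3. *If $\bar\rho$ is very generic, then $M(\sigma)\cong B$ and $M(\sigma')=0$ for all other Serre weights $\sigma'$.*

*Proof.* We use the following known facts. The words "deep" and "sufficiently generic" refer to bounds depending only on $n$.

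* (a) The algebraic stack $\mathcal C_\sigma$ has dimension $d$. It is dominated by a family of successive extensions of rank one modules with inertial exponents $\lambda+\eta$. Framed deformation rings are versal for the Emerton–Gee stack [EG, §§3.6, 5.5, 6.5].
* (b) For a sufficiently generic tame type $\tau$, the components of the special fibre of the potentially crystalline stack $\mathcal X^{\eta,\tau}$ are the $\mathcal C_{\sigma'}$ with $\sigma'\in\mathrm{JH}(\overline{\sigma(\tau)})$ [LLLM, Thm. 7.4.2].
* (c) If $\sigma'$ is an obvious weight of a sufficiently generic semisimple $\bar\rho'$, then $\bar\rho'\in\mathcal C_{\sigma'}$. There is a tame $\tau$ with $\sigma'\in\mathrm{JH}(\overline{\sigma(\tau)})$ and $R^{\eta,\tau}_{\bar\rho'}$ formally smooth ([LLL, §§3.4, 4.1], [LLLM, §7.4]).
* (d) If $\bar\rho$ has a potentially semistable lift of weight $\eta$ and tame type $\tau$, then genericity of either $\tau$ or $\bar\rho^{\rm ss}$ implies genericity of the other, with a loss bounded in terms of $n$ ([En], [LLL, §§3.2, 3.3]).
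* (e) Suppose $\sigma'$ is deep and covers $\sigma$, meaning that $\sigma$ occurs in every generic Deligne–Lusztig reduction containing $\sigma'$. Then $\sigma'=\sigma$. This follows from the description of covering by the upper arrow order [LLLM, §2.3], since $\sigma$ lies in the highest restricted alcove.
* (f) The projective cover of $\sigma$ over $\mathrm{GL}_n(\mathbb F_{p^f})$ has dimension $(n!)^fp^d$. This again uses the highest alcove [Hu, Ch. 10].

By (b) and (d), $\bar\rho^{\rm ss}$ is sufficiently generic, so $R$ is formally smooth. Also, every $\sigma'$ with $M(\sigma')\ne0$ is deep.

Let $\mathfrak q$ cut out the pullback of $\mathcal C_\sigma$. Then $B$ is regular, of codimension $b$ in $R/p$. As $\mathcal C_\sigma$ is algebraic, the versal map comes from a flat map $\operatorname{Spec}B\to\mathcal C_\sigma$. Now (a) gives (1).

If $M(\sigma')_{\mathfrak q}\neq0$, then $\sigma'$ covers $\sigma$ by (A2) and (b), so $\sigma'=\sigma$. Apply (c) to a split representation having $\sigma$ as an obvious weight. We get a type $\tau$ such that the special fibre of $\mathcal X^{\eta,\tau}$ is generically reduced along $\mathcal C_\sigma$. By minimality, $M(\sigma)_{\mathfrak q}$ has length at most one. Then (f) gives (2).

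By (A1), each nonzero $M(\sigma')$ is Cohen–Macaulay of dimension $\dim B$. In the very generic case its support is $\operatorname{Spec}B$, so $\sigma'=\sigma$. The module $M(\sigma)$ has generic length one and no embedded primes, so it is killed by $\mathfrak q$. It is therefore free of rank one over the regular ring $B$. ∎

**Remark 3.2.** A sufficiently generic semisimple $\bar\rho$ has an obvious weight in each restricted alcove. By (b) and (c) it is generic in our sense.

### 3.2 A rough estimate

Lift $B\to\mathbf k$ to a map $\mathcal O[[z]]\to W(\mathbf k)$. This gives a flat map
$$R\to A:=W(\mathbf k)[[x_1,\dots,x_b]].$$
We call a matrix over the completion of $R((T))$ or $A((T))$ *overconvergent* if its pole order modulo $\mathfrak q^m$ is $O(m)$. Let $D$ be the universal $(\varphi,\Gamma)$-module over $R$. The next lemma follows the method of Cherbonnier and Colmez [CC].

**Lemma 3.3.**

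1. *If $P^{\pm1}$ and $\widetilde P^{\pm1}$ are overconvergent and $P\varphi(Z)=Z\widetilde P$, then $Z$ is overconvergent.*
2. *After adding a trivial module, $D$ has a basis in which the matrix $P$ of $\varphi$ and its inverse are overconvergent. Moreover, the matrix $U$ of some $\gamma_1=\gamma^{p^a}$ is overconvergent and congruent to $1$ modulo $(\mathfrak q,T)$.*

*Proof.* (1) Put $w_c(\sum a_\nu T^\nu)=\inf(\nu+c\operatorname{ord}_{\mathfrak q}a_\nu)$. Modulo any power of the maximal ideal, $w_c(Z)$ is not $-\infty$. For $c$ large we have
$$p\,w_c(Z)=w_{pc}(\varphi Z)\ge w_{pc}(Z)-C\ge w_c(Z)-C .$$
This bounds $w_c(Z)$ from below, uniformly in the chosen power.

(2) The ring $B((T))$ is a localization of a regular local ring, so $D_B$ is stably free. We may assume it is free. Choose $a$ so that $\gamma_1-1$ raises the $T$-adic order by at least $2$. On the completion of $\operatorname{End}(D_B)$, pole orders satisfy
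$$\operatorname{pole}(\varphi Z)\le p\operatorname{pole}(Z)+C,\qquad\operatorname{pole}(\psi Z)\le\operatorname{pole}(Z)/p+C,$$
$$\operatorname{pole}(Z)\le\operatorname{pole}((\gamma_1-1)Z)+C\quad\text{if }\psi Z=0 .$$
These bounds hold uniformly modulo all powers of $\mathfrak m_B$. For the last one, write $Z=\sum_{p\nmid i}(1+T)^i\varphi^{a+1}(Z_i)$. Then $\gamma_1-1$ replaces $Z_i$ by $(1+T)^{iu}\gamma_1Z_i-Z_i$ for a unit $u$, which raises its order by exactly one.

Lift the matrices of $D_B$ to $P_0,U_0$ with finite poles. We construct a basis in which
$$P=\Big(1+\sum_{m\ge1}P_m\Big)P_0,\qquad U=\Big(1+\sum_{m\ge1}U_m\Big)U_0,$$
where $P_m,U_m$ have coefficients in $\mathfrak q^m$ and poles of order at most $C'(2m-1)$ and $C'(2m-1)/p$ respectively. Here $C'$ is a large constant.

Suppose this is done modulo $\mathfrak q^m$. The relation $P\varphi(U)=U\gamma_1(P)$ gives, modulo $\mathfrak q^{m+1}$,
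$$(\gamma_1-1)P_m-(\varphi-1)U_m=Q_m .$$
The term $Q_m$ is at most quadratic in the earlier terms. It has pole order at most $C'(2m-2)+C$, with $C$ independent of $m$ and $C'$.

A change of basis by $1+Z$ adds $(1-\psi)Z$ to $\psi P_m$. Since $\psi$ is topologically nilpotent modulo the elements of pole order at most $C$, we can arrange that $\operatorname{pole}(\psi P_m)\le C$. Applying $\psi$ to the equation then bounds $\operatorname{pole}(U_m)$ by $C'(2m-2)/p+C$. The third estimate, applied to $P_m-\varphi\psi P_m$, bounds $\operatorname{pole}(P_m)$ by $C'(2m-2)+C$. This completes the induction. ∎

For rational $0<r\le1$, let $R_r$ be the completion of $R[1/p]$ for the Gauss valuation $\operatorname{val}_r$ with $\operatorname{val}_r(p)=1$, $\operatorname{val}_r(x_i)=r$ and $\operatorname{val}_r(z_i)=0$.

Overconvergent matrices can be evaluated over $R_r$ at $T=\zeta_{p^N}-1$ as soon as $\operatorname{val}(T)\le r/C$. On the resulting module, $p^{-1}\log\gamma$ is linear. Up to a shift of $j$, its characteristic polynomial does not depend on $N$, because $P$ intertwines consecutive levels. At each closed point it is the Sen polynomial [Bg, §5]. So the coefficients $s_{j,k}$ ($1\le k\le n$) of the Sen polynomial lie in every $R_r$.

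**Corollary 3.4.** *We have $\operatorname{val}_r(s_{j,k})\ge k\log_pr-C$, with $C$ independent of $r$.*

*Proof.* Choose $N$ with $r/(pC)<\operatorname{val}(T)\le r/C$, for $C$ large. Then $\gamma_1-1$ raises valuations by at least $\operatorname{val}(T)$. Its logarithm has valuation at least $\min_i(p^i\operatorname{val}(T)-i)\ge\log_pr-C$. ∎

### 3.3 A sharper estimate

Let $y=(y_i)$ be a finite family in the maximal ideal of $\bar A=\mathbf k[[x]]$, with positive integer weights, which contains the $x_i$ with weight one. Let $F_m\bar A$ be the ideal generated by the monomials of weight at least $m$, and put
$$\operatorname{vol}(y)=\lim_{m\to\infty}\frac{b!\,\dim_{\mathbf k}\bar A/F_m\bar A}{m^b}.$$
Lift $y$ to $A$. Give $W(\mathbf k)[[y]]$ the Gauss valuation in which $y_i$ has valuation $r$ times its weight. We write $\operatorname{val}_r^y$ for the quotient valuation on $A[1/p]$, and $A_r$ for the completion. There is a natural map $R_r\to A_r$.

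**Proposition 3.5.** *There is such a family with*
$$\operatorname{vol}(y)\ge\prod_{\alpha>0}(\operatorname{ht}\alpha)^{-f}$$
*such that, for all large $N$ and $r=p^{-N-1}$,*
$$\operatorname{val}^y_r(p^ks_{j,k})\ge-kN .$$

*Proof.* By Lemma 3.3 we can base change $D$ to $A$. We take $\Delta$-invariants, and write $P,U$ for the matrices of $\varphi,\gamma$. By Proposition 3.1(1) we may assume that they are upper triangular modulo $\mathfrak m_A$. We call $i-i'$ the *height* of the entry $(i,i')$.

**Step 1.** We choose $y$ and a basis so that, modulo $p$, the entries of $P,U$ of height $\ell>0$ have coefficients in $F_\ell$.

We argue by induction on $\ell$, starting from $y=x$. Suppose that entries of height $\ell'>0$ lie in $F_{\min(\ell,\ell')}$. A product of two lower entries of total height $>\ell$ then lies in $F_{\ell+1}$. So the entries of height $>\ell$ define a $1$-cocycle with coefficients in $F_\ell/F_{\ell+1}$. It lives in the Herr complex of the quotient of $\operatorname{End}(D_B\otimes\mathbf k((T)))$ by the entries of height $\le\ell$.

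Each rank one constituent of this quotient has $H^0=H^2=0$, hence $\dim H^1=f$ [EG, §5.1]. So the $H^1$ of the quotient has dimension
$$n_\ell=f\cdot\#\{\alpha>0:\operatorname{ht}\alpha>\ell\}.$$
After a change of basis, the cocycle is a combination of $n_\ell$ fixed cocycles, with coefficients in $F_\ell$. We add these $n_\ell$ coefficients to $y$, with weight $\ell+1$. This proves the induction step.

**Step 2.** We bound the volume. Each added element of weight $\ell+1$ is a combination of monomials of weight $\ge\ell$ in the previous ones. Fix $m$ and let the coefficients of these combinations vary; modulo $\mathfrak m_{\bar A}^m$ they range over an affine space. The colength of $F_m$ is upper semicontinuous on this space.

For general coefficients, a change of coordinates makes the filtration monomial in $b$ variables, exactly $n_\ell$ of which have weight $>\ell$. The product of these weights is $\prod_\alpha(\operatorname{ht}\alpha)^f$. This gives the lower bound for $\operatorname{vol}(y)$.

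**Step 3.** We set up valuations adapted to $\varphi$. Lift the rank one constituents to unramified twists of Wach modules of crystalline characters. Their direct sum $D_0$ has diagonal overconvergent matrices $P_0,U_0$, with $U_0\equiv1\pmod Y$.

On $\operatorname{End}(D_0)/p$ define a valuation $w$ by $w(Y^\nu E_{ii'})=\nu-\theta_{ii'}$, where the $\theta_{ii'}$ are determined by $w(\varphi Z)=p\,w(Z)$. The number $(p-1)\theta_{ii'}$ is a convex combination of the $k_{i,j}-k_{i',j}$. Put $c=5/(p-1)$, which is less than $1/2$. For $i<i'$ we get
$$c(i'-i)<\theta_{ii'}<(1-c)(i'-i),\qquad\theta_{ii'}\not\equiv0,\pm\tfrac1{p-1}\pmod{\mathbb Z}.\tag{3.1}$$

The operator $1-\psi$ is onto on $\Delta$-invariants. Indeed, $\psi$ increases $w$ when $w<-1/(p-1)$. Its right inverse $Z\mapsto T^{p-1}\varphi(Z)$, averaged over $\Delta$, increases $w$ when $w>-1/(p-1)$. The value $-1/(p-1)$ does not occur, by (3.1).

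Extend $F_\bullet$ to $A$ by giving $p$ a large weight $L$. Let $\mathfrak J$ be the non-unital ring of matrices whose diagonal entries lie in $F_1$ and whose entries of height $\ell>0$ lie in $F_\ell$. By Step 1,
$$P=(1+P')P_0,\qquad U=(1+U')U_0,\qquad P',U'\in\mathfrak J .$$
To a term $aY^\nu E_{ii'}$ with $a$ of order $m$ for $F_\bullet$, attach
$$\mu=2m+i'-i,\qquad w_c=\nu-\theta_{ii'}+c\mu .$$
Extend both to sums by taking infima. Then $\mu\ge1$ on $\mathfrak J$, and $\mathfrak J$ is complete for the multiplicative filtration by $\mu$. Since $1-\psi$ is onto, successive changes of basis in $1+\mathfrak J$ achieve $\psi(P')=0$.

We have
$$w_{pc}(\varphi Z)=p\,w_c(Z),\qquad w_c(\psi Z)\ge\frac{w_{pc}(Z)-1}p,\tag{3.2}$$
$$w_{pc}(Z)\ge w_{pc}((\gamma-1)Z)-3\quad\text{if }\psi Z=0.\tag{3.3}$$
To check these we may use the formulas for $\varphi,\psi,\gamma$ in characteristic $p$. The corrections divisible by $p^i$ have poles of order $O(i)$, and are negligible for $L$ large. If $Z=\sum_{i=0}^{p-1}(1+T)^i\varphi(Z_i)$, then $w_{pc}(Z)-p\min w_c(Z_i)$ lies in $[0,1]$. This gives (3.2). For $i\ne0$, the operator $\gamma-1$ raises $w_c(Z_i)$ by exactly $w(T)=1/(p-1)$. This gives (3.3).

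**Step 4.** We claim that $w_c(U')\ge4/(p-1)$ and $w_{pc}(P')\ge1$. The commutation relation reads
$$(\gamma-1)P'=(\varphi-1)U'+P'\varphi(U')-U'\gamma(P').\tag{3.4}$$
Applying $\psi$ gives $U'=\psi\big(U'+U'\gamma(P')\big)$.

We prove the claim modulo terms with $\mu>\mu_0$, by induction on $\mu_0$. In this quotient no valuation is $-\infty$, and the induction hypothesis applies to each factor of a product. As $\mu\ge1$, we have $w_{pc}(U')\ge w_c(U')+5$. So (3.2) gives
$$p\,w_c(U')\ge w_c(U')+4,$$
which is the first bound. The right side of (3.4) then has $w_{pc}\ge4$, and (3.3) gives the second.

**Step 5.** By Step 4, every term $aY^\nu E_{ii'}$ of $U'$, with $a$ of order $m$, satisfies
$$\nu+m\ge(1-2c)m+\theta_{ii'}-c(i'-i).$$
The right side is positive. For $i<i'$ this follows from (3.1). For $i=i'$ it follows from $m\ge1$. For $i>i'$ it follows from $m\ge i-i'$ and (3.1). As $\nu$ and $m$ are integers, $\nu+m\ge1$.

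Let $r=p^{-N-1}\le1/L$, and evaluate at $T=\zeta_{p^{N+2}}-1$, where $\operatorname{val}(Y)=r$. The matrix $U$ converges there over $A_r$, and $U-1$ has valuation at least $r$. So $\gamma-1$ raises valuations by at least $r$, and $\log\gamma$ has valuation at least
$$\min_i(p^ir-i)=-N .$$
By Step 4, $P^{\pm1}$ is overconvergent and converges at all higher levels. By Lemma 3.3(1), our basis therefore computes the image in $A_r$ of the Sen polynomial. The coefficients of the characteristic polynomial of $\log\gamma$ are the $p^ks_{j,k}$, up to a shift of $j$. The estimate follows. ∎

## 4 The characteristic cycle of $\pi^\vee$

We prove Theorems 1.2 and 1.3.

### 4.1 Preliminaries on filtered modules

Let $\mathcal O'$ be $\mathcal O[[z]]$ or the Witt ring of a perfect extension of $\mathbb F$. Let $\mathcal A=\mathcal O'[[y]][[K_1]]$, where the variables $y_i$ have positive rational weights and the $\mathsf X_{ii'l}$ have weight one. Then $\operatorname{gr}(\mathcal A/p)=(\mathcal O'/p)[y,X]$. For rational $0<\beta<1/(p-1)$ put
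$$\operatorname{val}_\beta\Big(\sum a_{\mu,\nu}\,y^\mu\mathsf X^\nu\Big)=\min\big(\operatorname{val}_p(a_{\mu,\nu})+\beta(|\mu|+|\nu|)\big),$$
where $|\cdot|$ is the weighted degree. The completion $\mathcal A_\beta$ of $\mathcal A[1/p]$ has graded ring $\operatorname{gr}(\mathcal A/p)[\varepsilon^{\pm1}]$, where $\varepsilon$ is the symbol of $p$ [ST, §4]. The next lemma is a variant of results in [ST] and [So].

**Lemma 4.1.** *Let $H$ be a finitely generated $p$-torsion-free $\mathcal A$-module. Filter $H/p$ and $H_\beta=\mathcal A_\beta\otimes_{\mathcal A}H$ using one finite generating set. For all small $\beta$,*
$$\operatorname{gr}H_\beta=\operatorname{gr}(H/p)[\varepsilon^{\pm1}].$$
*If $\mathcal O'=\mathcal O[[z]]$, a nonzero element of $H_\beta$ remains nonzero in the completion in which the $z_i$ have sufficiently small positive valuation.*

*Proof.* Choose a strict exact sequence $\bar L_2\to\bar L_1\to\bar L_0\to H/p\to0$ with finite filtered free terms. As $H$ is $p$-torsion-free, it lifts to an exact sequence over $\mathcal A$.

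For small $\beta$, the multiples of $p$ in the finitely many matrix entries do not contribute to symbols. So the graded complex over $\mathcal A_\beta$ is $\operatorname{gr}\bar L_\bullet[\varepsilon^{\pm1}]$, which is exact in degree one. By completeness the presentation of $H_\beta$ is strict. This proves the first assertion.

For the second, repeat the argument with $\operatorname{gr}H_\beta$ and its $z$-adic filtration in place of $H/p$. This filtration is separated, because the graded pieces of $\operatorname{gr}(H/p)$ are finite $B$-modules. So a nonzero element has a nonzero symbol for the perturbed valuation. ∎

**Lemma 4.2.** *Let $H$ be an $\mathcal A/p$-module with a good filtration. Let $\underline t$ be an $H$-regular sequence of central elements, with symbols $\underline{\bar t}$. Suppose that $\operatorname{gr}H/(\underline{\bar t})$ is finite over the polynomial ring in $X$ over the residue field, and of dimension at most $d$. Then*
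$$\mathcal Z(H/\underline tH)=\sum_i(-1)^i\mathcal Z\big(H_i(\underline{\bar t};\operatorname{gr}H)\big),$$
*where $H_i$ denotes Koszul homology.*

*Proof.* The spectral sequence of the filtered Koszul complex converges after finitely many pages, since the filtrations are good. The alternating sum of cycles is the same on each page. ∎

Let $C_{j,k}$ be the central element of the enveloping algebra which acts by $s_{j,k}$ in (A3). It has degree $k$, and its leading term is $\pm c_k$ on the $j$-th factor $\mathfrak{gl}_n$.

Put $\beta_N=1/(p^N(p-1))$. For $\operatorname{val}_{\beta_N}$, the series $\log(1+\mathsf X)$ has exactly two leading terms, namely $\mathsf X^{p^N}/p^N$ and $\mathsf X^{p^{N+1}}/p^{N+1}$. For large $N$ the lower degree terms of $C_{j,k}$ are negligible. Hence
$$\operatorname{val}_{\beta_N}(p^kC_{j,k})=k\Big(\frac1{p-1}-N\Big),\qquad\operatorname{gr}(p^kC_{j,k})=\pm\sum_{l=0}^k\varepsilon^{-kN-l}\,h_{j-N,k,l}^{p^N}.\tag{4.1}$$
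By Lemma 4.1, if an element kills $H_\beta$ for small $\beta$, then each $\varepsilon$-coefficient of its symbol kills $\operatorname{gr}(H/p)$.

### 4.2 Flatness

Take $\mathcal O'=\mathcal O[[z]]$ and $y=x$, with any weights. By (A3) and the second part of Lemma 4.1,
$$(C_{j,k}-s_{j,k})M_\beta=0\quad\text{for all small }\beta.\tag{4.2}$$

**Proposition 4.3.** *The $B[X]$-module $\operatorname{gr}_{\mathfrak m}(M/\mathfrak qM)$ is killed by a power of each $h_{j,k,l}$. The module $M$ is flat over $R$, and $\pi^\vee$ is Cohen–Macaulay of dimension $d$.*

*Proof.* Give the $x_i$ a large weight. By Corollary 3.4, $s_{j,k}$ then has larger valuation than $C_{j,k}$ at $\beta_N$, for all large $N$. By (4.1) and (4.2), powers of the $h_{j,k,l}$ kill $\operatorname{gr}(M/p)$. They therefore kill its quotients $\operatorname{gr}_{\mathfrak m}(M/\mathfrak qM)$ and $\operatorname{gr}\pi^\vee$. Proposition 2.1 gives $\dim\pi^\vee\le d$.

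By (A1), $M$ is Cohen–Macaulay over $R[[K_1]]$ of dimension $\dim R+d$. The remaining assertions follow from miracle flatness [GN, Prop. A.30]. ∎

We will base change $M$ to $A$ and along local maps $R\to W(\mathbf k')[[t]]$. Each of these maps is a flat map followed by a quotient by part of a regular system of parameters. So the completed base changes are flat over the new coefficient ring. They inherit (4.2).

### 4.3 The upper bound

**Proposition 4.4.** *We have $e(\pi^\vee)<2e_0$.*

*Proof.* Put $M_A=A[[K_1]]\otimes_{R[[K_1]]}M$ and $H=M_A/p$. Take the family $y$ of Proposition 3.5, and let $\kappa=1+n/p$. We regard $M_A$ as a module over $W(\mathbf k)[[y]][[K_1]]$, with the weights of $y$ multiplied by $\kappa$.

**Step 1.** We show that powers of the $h_{j,k,l}$ kill $\operatorname{gr}H$.

Choose monomials in $y$ which form a basis of $\operatorname{gr}\bar A$. By Lemma 4.1 for the trivial group, they form an orthogonal basis of $A_r$ for all small $r$. Expand $p^ks_{j,k}$ in this basis. Consider a term whose monomial has weight $m$ before rescaling, and write the valuation of its coefficient as $-kN-l$. Then $l$ is an integer, since $W(\mathbf k)$ is unramified. Proposition 3.5 for $N$ and for $N-1$ gives
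$$m\ge l\,p^{N+1},\qquad m\ge(k+l)\,p^N .$$
It follows that
$$\kappa m>p^N\big(k+l(p-1)\big).$$
For $l\ge1$ use the first inequality, and for $l=0$ the second. For $l<0$ the right side is negative.

This inequality says that our term has $\operatorname{val}_{\beta_N}$ greater than $k(\frac1{p-1}-N)$. The claim follows from (4.1) and (4.2).

**Step 2.** We bound $e(H/\mathfrak m_AH)$. By Proposition 3.1(2), $H$ is generated over $\mathbf k[[K_1]]$ by at most $(n!)^fp^d$ elements. We use these generators to filter $H$. Then $\mathfrak m^mH\subset\mathrm{Fil}^mH$, so
$$\dim_{\mathbf k}H/\mathrm{Fil}^mH\le\big((n!)^fp^d+o(1)\big)\frac{m^{b+d}}{(b+d)!}.$$

Choose a homogeneous system of parameters of $\operatorname{gr}\bar A$ and lift it to $\underline t$ in $\bar A$. By flatness, $\underline t$ is $H$-regular and
$$e(H/\underline tH)=\operatorname{length}(\bar A/\underline t)\cdot e(H/\mathfrak m_AH).$$
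By Step 1, Lemma 4.2 applies to $H$ and $\underline t$. Compare the Hilbert series of the Koszul complexes of $\operatorname{gr}H$ and of $\operatorname{gr}\bar A$. We obtain
$$\dim_{\mathbf k}H/\mathrm{Fil}^mH=\big(e(H/\mathfrak m_AH)\,\kappa^{-b}\operatorname{vol}(y)+o(1)\big)\frac{m^{b+d}}{(b+d)!}.$$
There are $n-l$ positive roots of height $l$. Therefore
$$e(H/\mathfrak m_AH)\le\kappa^b(n!)^f\prod_{l=1}^{n-1}(lp)^{f(n-l)}\le\kappa^be_0<2e_0 .$$
The last inequality holds because $p>2nb$.

**Step 3.** We show that $e(\pi^\vee)=e(H/\mathfrak m_AH)$. By Proposition 4.3, Lemma 4.2 applies to $M/\mathfrak qM$, with its $\mathfrak m$-adic filtration and the sequence $z_1,\dots,z_g$. Each graded piece is a finite $B$-module, so its Koszul Euler characteristic is its rank. This rank is the dimension of the corresponding graded piece of $H/\mathfrak m_AH$. ∎

### 4.4 General arcs

We construct arcs along which the support lies in an integral fibre of $h$.

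Let $\mathcal Q$ be the completion of the skew field of fractions of $\Lambda$ for the $\mathfrak m$-adic valuation. Let $\mathcal Q^\circ$ be its valuation ring and $\varpi$ a uniformizer. By (A1), $\mathcal Q\otimes_\Lambda M_0/p$ is nonzero and finite-dimensional. Let $V$ be a simple quotient of it as a $\mathcal Q\otimes R$-module. The annihilator $\mathfrak p_V\subset R$ of $V$ is prime, and $\operatorname{Frac}(R/\mathfrak p_V)$ acts on $V$. We have $\mathfrak p_V\ne\mathfrak m_R$, since $\pi^\vee$ is a torsion $\Lambda$-module.

**Lemma 4.5.** *There are a field $\mathbf k_0\supset\mathbb F$, a local map $\xi:R\to\mathbf k_0[[t]]$ with kernel $\mathfrak p_V$, and a $\mathcal Q^\circ$-lattice $L\subset V$ on which the action of $R$ extends to $\mathbf k_0[[t]]$. Moreover $t^mL=\varpi^\ell L$ for some $m,\ell>0$.*

*Proof.* Since $\mathcal Q^\circ$ is complete, a $\mathcal Q^\circ$-submodule of $V$ containing a lattice is either a lattice or contains a line. If it is $R$-stable, so is the largest subspace it contains. In that case it is a lattice or all of $V$.

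Let $L_0$ be the image of $\mathcal Q^\circ\otimes M_0$. Let $\mathcal O_V$ be the ring of elements of $\operatorname{Frac}(R/\mathfrak p_V)$ whose powers are bounded on $V$. If $\phi\notin\mathcal O_V$, then $\sum_{i\ge1}\phi^iL_0=V$. So $L_0\subset\sum_{i=1}^{i_0}\phi^iL_0$ for some $i_0$, and this lattice is stable under $\phi^{-1}$. Thus $\mathcal O_V$ is a valuation ring.

Suppose that $\mathcal O_VL_0=V$. Then $\varpi^{-1}L_0\subset R'L_0$ for a finitely generated $R$-subalgebra $R'$ of $\mathcal O_V$. The lattice $R'L_0$ would be stable under $\varpi^{-1}$, which is absurd. So $L=\mathcal O_VL_0$ is a lattice.

The function $\phi\mapsto\operatorname{length}(L/\phi L)$ is then a discrete valuation with ring $\mathcal O_V$. It is positive on $\mathfrak m_R$, which acts topologically nilpotently. The completion $\mathbf k_0[[t]]$ of $\mathcal O_V$ acts on $L$.

Put $\ell=\operatorname{length}(L/tL)$ and $m=\dim V$. The operation $\Phi(L')=\varpi^{-\ell}t^mL'$ preserves volumes of lattices. If $\sum_{i\ge0}\Phi^iL$ were $V$, then as above some lattice containing $L$ would be stable under $\Phi^{-1}$. By volume it would be stable under $\Phi$, a contradiction. So this sum is a lattice, and $\Phi$ fixes it. We replace $L$ by it. ∎

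Let $\mathbf k'$ be an algebraic closure of $\mathbf k_0$, and let $M_\xi$ be the base change of $M$ to $\mathbf k'[[t]]$. Give $t$ the weight $a=\ell/m$. We now write $h_1,\dots,h_b$ for the components of $h$.

**Proposition 4.6.** *For some $N$ and some $c\in\mathbb A^b(\mathbf k')$ with $\Xi(c)\ne0$, the module $\operatorname{gr}M_\xi$ is killed by homogeneous elements*
$$h_i^{p^N}-c_i^{p^N}t^{m_i},\qquad1\le i\le b.\tag{4.3}$$

*Proof.* Let $g=\Xi\circ h$, and let $\tilde g\in\Lambda$ have symbol $g$. We first show that $tg$ is not nilpotent on $\operatorname{gr}M_\xi$. We may check this over $\mathbf k_0$.

Over $\mathbf k_0$ there is a nonzero map $M_\xi\to L$, which sends $\mathrm{Fil}^\nu$ into $\varpi^{\lfloor\nu\rfloor-C}L$. The operator $(t\tilde g)^i$ raises the valuation of each nonzero vector of $V$ by $i(a+\deg g)+O(1)$. If $tg$ were nilpotent, this operator would raise the filtration on $M_\xi$ at a strictly larger rate. This is a contradiction.

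Lift $\xi$ to $R\to W(\mathbf k')[[t]]$ and apply (4.2) at $\beta_N$, for a large $N$. If some $s_{j,k}$ had smaller valuation than $C_{j,k}$, a power of $t$ would kill $\operatorname{gr}M_\xi$. We have just excluded this. So the $\varepsilon$-coefficients of the symbols of the $C_{j,k}-s_{j,k}$ give relations of the form (4.3). Since $tg$ is not nilpotent, $\Xi(c)\ne0$. ∎

**Lemma 4.7.** *Let $\mathcal O_1$ be a complete discrete valuation ring with perfect residue field containing $\mathbb F$. Give its uniformizer $t$ a positive rational weight, such that $p$ is zero or has weight $>1$. Let $H$ be a finitely generated $\mathcal O_1[[K_1]]$-module such that $\operatorname{gr}H$ is killed by elements (4.3) with $\Xi(c)\neq0$. Then every $t$-torsion-free subquotient $H'$ of $H$ satisfies*
$$\mathcal Z(H'/t)\in\mathbb Z_{\ge0}\,[\mathcal N].$$
*The hypothesis is preserved by finite extensions of $\mathcal O_1$.*

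*Proof.* A finite extension replaces the symbol of $t$ by a unit times a power of the new variable. This changes $c$ by a weighted homothety, which proves the last assertion.

Adjoining a root of $t$ does not change the reduction of $H'$. So we may assume that $t$ has weight $1/w$ for an integer $w$. Then $\operatorname{gr}H'$ is supported on
$$\mathcal Y=\{h_i(X)=c_i\,t^{w\deg h_i}\text{ for all }i\}\subset\mathbb A^1\times\mathbb E .$$
By Propositions 2.1 and 2.2, $\mathcal Y$ is flat over $\mathbb A^1$ and integral, with fibre $\mathcal N$ at $t=0$. By Lemma 4.2, $\mathcal Z(H'/t)$ is $[\mathcal N]$ times the generic length of $\operatorname{gr}H'$ along $\mathcal Y$. ∎

### 4.5 Proof of the theorems

*Proof of Theorem 1.2.* The module $M_\xi$ is $t$-torsion-free, and its reduction is the base change of $\pi^\vee$ to $\mathbf k'$. By Proposition 4.6 and Lemma 4.7, $\mathcal Z(\pi^\vee)$ is an integer multiple of $[\mathcal N]$. This integer is positive by Proposition 4.3 and less than two by Proposition 4.4. ∎

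*Proof of Theorem 1.3.* The relations (4.3) can be checked on generators. They amount to finitely many identities in $M_\xi/(t^C,\mathfrak m^C)$, for $C$ large. These identities, together with $\xi$ modulo $t^C$, are defined over a finitely generated $\mathbb F$-subalgebra of $\mathbf k'$ containing $\Xi(c)^{-1}$. Specializing to a finite field $\mathbb F'$, we obtain a map $R\to\mathbb F'[t]/t^C$ for which they still hold.

Let $E$ be totally ramified of degree $C$ over $W(\mathbb F')[1/p]$. Since $R$ is a power series ring, our map lifts to $x_0:R\to\mathcal O_E$. If $x:R\to\mathcal O_{E'}$ is congruent to $x_0$ modulo $p$, with $E'/E$ finite, then Lemma 4.7 applies to $M_x$.

A proper closed $K_1$-stable subspace of $\Pi_x$ is dual to $M_x/H$, for a nonzero saturated submodule $H$. The reduction of $H$ is a nonzero submodule of a Cohen–Macaulay module of dimension $d$. Its cycle is therefore a positive multiple of $[\mathcal N]$. By Theorem 1.2, the reduction of $M_x/H$ has cycle zero. ∎

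## 5 Irreducibility

We pass from arcs to a Zariski open set and prove Theorem 1.1. In this section $\bar\rho$ is very generic.

### 5.1 Submodules and quotients of $\pi^\vee$

Let $\Sigma$ be the set of irreducible subquotients of the $G$-representation $\pi$ whose duals have dimension $d$. By additivity of $e$, the representation $\pi$ has a finite filtration in which each graded piece either belongs to $\Sigma$ or has no subquotient in $\Sigma$.

**Lemma 5.1.** *Every nonzero $G$-stable submodule or quotient of $\pi^\vee$ has a subquotient dual to an element of $\Sigma$. The same holds after any finite extension of $\mathbb F$.*

*Proof.* Let $\pi'$ be an admissible representation whose $K_0$-socle is a single deep weight $\sigma'$. We claim that $\sigma'$ generates an irreducible principal series.

The spherical Hecke algebra acts on the line $\operatorname{Hom}_{K_0}(\sigma',\pi')$. Suppose one of its standard generators acts by zero. By weight cycling [EGH, §2.3], the socle then contains a constituent of the kernel of the natural map onto $\sigma'$ from the corresponding finite parabolic induction. This is impossible, because $\sigma'$ occurs only once in that induction. So all the eigenvalues are nonzero, and the claim follows from [He, Thms. 1.1 and 3.1].

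This principal series is contained in every nonzero subrepresentation of $\pi'$, and its dual has dimension $d$. By Proposition 3.1(3) we can take $\pi'=\pi$. This settles the case of quotients of $\pi^\vee$.

For submodules we use $\mathrm E^b=\operatorname{Ext}^b_\Lambda(-,\Lambda)$, with the $G$-action of [Ko]. Write $\mathrm E^b(\pi^\vee)=(\pi^*)^\vee$. By flatness, the Koszul complex of $M/p$ over $R/p$ is a projective resolution of $\pi^\vee$ in compact $\mathbb F[[K_0]]$-modules. The module $\pi^\vee$ has projective dimension $b$, so
$$\mathrm E^b(\pi^\vee)\otimes_{\mathbb F[[K_0]]}\sigma'^\vee\cong\operatorname{Ext}^b_{\mathbb F[[K_0]]}(\pi^\vee,\sigma'^\vee)\cong\operatorname{Tor}^{R/p}_b(M(\sigma'),\mathbb F)^\vee .$$
By Proposition 3.1(3), the $K_0$-socle of $\pi^*$ is $\sigma^\vee$. So all nonzero subrepresentations of $\pi^*$ contain one fixed principal series $J$.

Let $H\subset\pi^\vee$ be nonzero and $G$-stable. It has dimension $d$, so the image $H'$ of $\mathrm E^b(\pi^\vee)\to\mathrm E^b(H)$ is nonzero. Hence $H'$ surjects onto $J^\vee$. Dualizing again gives
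$$\mathrm E^b(J^\vee)\subset\mathrm E^b(H')\subset\pi^\vee,$$
and $\mathrm E^b(H')$ contains $H$ with quotient of dimension $<d$. So $H\cap\mathrm E^b(J^\vee)$ has dimension $d$. By [Ko], $\mathrm E^b(J^\vee)$ is dual to a principal series, so it has finite length. Hence $H$ has a simple subquotient of dimension $d$. ∎

### 5.2 An exact functor

The construction below goes back to Gabriel, and was used for $\mathrm{GL}_2(\mathbb Q_p)$ by Paškūnas [Pa].

Let $I$ be an injective envelope of $\bigoplus_{\pi'\in\Sigma}\pi'$ in the category of smooth $G$-representations on torsion $\mathcal O$-modules, and let $\mathcal E=\operatorname{End}_G(I)$. Consider the representations $W$ such that $\operatorname{Hom}_G(W',I)$ is finite for all finitely generated $W'\subset W$. For these put
$$\mathcal F(W)=\varinjlim_{W'}\operatorname{Hom}_G(W',I)^\vee .$$
The functor $\mathcal F$ is exact and commutes with direct sums. It kills $W$ if and only if $W$ has no subquotient in $\Sigma$.

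**Lemma 5.2.** *Let $\Omega\subset\mathcal F(W)$ be an $\mathcal E$-submodule. Let $W_\Omega$ be the largest subrepresentation with $\mathcal F(W_\Omega)\subset\Omega$. Then $\mathcal F(W_\Omega)=\Omega$.*

*Proof.* We may assume that $W$ is finitely generated. Then $W_\Omega$ is the common kernel of the finitely many maps in $\Omega^\perp\subset\operatorname{Hom}_G(W,I)$. These maps embed $W/W_\Omega$ in a finite power of $I$. By injectivity, $\operatorname{Hom}_G(W/W_\Omega,I)=\mathcal E\,\Omega^\perp=\Omega^\perp$. ∎

Note that $W_\Omega$ is stable under every $G$-endomorphism of $W$ which preserves $\Omega$.

Put $\mathcal P=\operatorname{Hom}_G(M^\vee,I)$. Since $M$ is flat over $R$ and $\operatorname{Hom}_G(\pi,I)$ is finite, $\mathcal P$ is a finite free $R$-module. It carries an $R$-linear action of $\mathcal E$. We define the open set
$$\mathcal U=\{\mathfrak p\in\operatorname{Spec}R:\ \mathcal E\text{ spans }\operatorname{End}_{k(\mathfrak p)}(\mathcal P\otimes_Rk(\mathfrak p))\}.$$

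**Proposition 5.3.** *The set $\mathcal U$ contains $\mathfrak p_V$ for every $V$ as in §4.4.*

*Proof.* Suppose not. By Burnside's theorem, after a finite extension of $\mathbf k'[[t]]$, the module $\mathcal P\otimes_{R,\xi}\mathbf k'[[t]]$ has a nonzero proper saturated $\mathcal E$-stable submodule.

The continuous $\mathbf k'$-dual of $M_\xi$ is a union of kernels of matrices over $R\otimes\mathbf k'$, acting on powers of $M^\vee[p]\otimes_{\mathbb F}\mathbf k'$. So $\mathcal F$ sends it to the continuous dual of $\mathcal P\otimes\mathbf k'[[t]]$. By Lemma 5.2, our submodule comes from a $G$-stable submodule $H\subset M_\xi$, which we may take to be saturated.

The functor $\mathcal F$ is nonzero on the duals of both $H/t$ and $(M_\xi/H)/t$. So both modules have dimension $d$. By Lemma 4.7, both cycles are positive multiples of $[\mathcal N]$. This contradicts Theorem 1.2. ∎

### 5.3 Proof of Theorem 1.1

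The open set $\mathcal U$ is nonempty by Proposition 5.3, hence dense in $\operatorname{Spec}R$.

(1) Let $x:R\to\mathcal O_E$ be a point of $\mathcal U[1/p]$, where $E$ is any finite extension of its residue field. A nonzero proper closed subrepresentation of $\Pi_x$ gives a nonzero proper saturated $G$-stable submodule $H\subset M_x$. By Lemma 5.1, the reductions of $H$ and of $M_x/H$ both have subquotients dual to elements of $\Sigma$. So $\operatorname{Hom}_G(H^\vee,I)$ is a nonzero proper saturated $\mathcal E$-submodule of $\mathcal P\otimes_{R,x}\mathcal O_E$. This contradicts $x\in\mathcal U$.

(2) Decompose $\mathcal Q\otimes M_0/p$ into indecomposable $\mathcal Q\otimes R$-modules. By Fitting's lemma, each element of $R$ is nilpotent or invertible on each summand. So there are only finitely many primes $\mathfrak p_V$, and an element outside all of them acts invertibly.

By Proposition 5.3 and prime avoidance, there is such an element $u$ which vanishes on the complement of $\mathcal U$. It is injective on $M_0/p$, hence on $M_0$. So $u$ is not a zero divisor in $\mathbb T$, and $\mathcal U\cap\operatorname{Spec}\mathbb T$ is dense.

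Moreover $M_0/(p,u)$ is a torsion $\Lambda$-module. Its $K_m$-coinvariants therefore have dimension $O(p^{m(fn^2-1)})$. Up to a factor depending only on the weight, this bounds the dimension of the space of forms of level $K_m$ killed by $u$. Since $M_0$ is free over $\mathcal O[[K_1]]$, the full space of forms has dimension a positive constant times $p^{mfn^2}$. The proportion of eigenforms outside $\mathcal U$ is therefore $O(p^{-m})$. ∎

## References

* [BB] L. Berger, C. Breuil, *Sur quelques représentations potentiellement cristallines de $\mathrm{GL}_2(\mathbb Q_p)$*, Astérisque 330 (2010).
* [Be] L. Bertoletti, *Finite length for unramified $\mathrm{GL}_2$: beyond multiplicity one*, arXiv:2505.20134; *non-semisimple case*, arXiv:2607.23129.
* [Bg] L. Berger, *Représentations $p$-adiques et équations différentielles*, Invent. Math. 148 (2002).
* [BHHMS1] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Conjectures and results on modular representations of $\mathrm{GL}_n(K)$ for a $p$-adic field $K$*, Mem. Amer. Math. Soc.
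* [BHHMS2] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Finite length for unramified $\mathrm{GL}_2$*, arXiv:2501.03644.
* [Bo] A. Bolsinov, *Compatible Poisson brackets on Lie algebras and completeness of families of functions in involution*, Math. USSR-Izv. 38 (1992).
* [CC] F. Cherbonnier, P. Colmez, *Représentations $p$-adiques surconvergentes*, Invent. Math. 133 (1998).
* [CEG+] A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Paškūnas, S. W. Shin, *Patching and the $p$-adic local Langlands correspondence*, Camb. J. Math. 4 (2016).
* [Co] P. Colmez, *Représentations de $\mathrm{GL}_2(\mathbb Q_p)$ et $(\varphi,\Gamma)$-modules*, Astérisque 330 (2010).
* [Di] P. Ding, *Finite length of locally analytic vectors for $\mathrm{GL}_2(F)$ and $D_F^\times$*, arXiv:2610.15841.
* [DLLM] A. Dotto, D. Le, B. V. Le Hung, S. Morra, *A note on finite length for $\mathrm{GL}_2$*, arXiv:2611.20896.
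* [DPS] G. Dospinescu, V. Paškūnas, B. Schraen, *Infinitesimal characters in arithmetic families*, Selecta Math. (2025), arXiv:2012.01041.
* [EG] M. Emerton, T. Gee, *Moduli stacks of étale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts*, Ann. of Math. Studies 215.
* [EGH] M. Emerton, T. Gee, F. Herzig, *Weight cycling and Serre-type conjectures for unitary groups*, Duke Math. J. 162 (2013).
* [Em] M. Emerton, *Local-global compatibility in the $p$-adic Langlands programme for $\mathrm{GL}_{2/\mathbb Q}$*, preprint (2011).
* [En] J. Enns, *On weight elimination for $\mathrm{GL}_n(\mathbb Q_{p^f})$*, Math. Res. Lett. 26 (2019).
* [GN] T. Gee, J. Newton, *Patching and the completed homology of locally symmetric spaces*, J. Inst. Math. Jussieu 21 (2022).
* [He] F. Herzig, *The classification of irreducible admissible mod $p$ representations of a $p$-adic $\mathrm{GL}_n$*, Invent. Math. 186 (2011).
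* [Hu] J. Humphreys, *Modular representations of finite groups of Lie type*, LMS Lecture Note Series 326.
* [Ko] J. Kohlhaase, *Smooth duality in natural characteristic*, Adv. Math. 317 (2017).
* [La] G. Laumon, *Un analogue global du cône nilpotent*, Duke Math. J. 57 (1988).
* [LLL] D. Le, B. V. Le Hung, B. Levin, *Weight elimination in Serre-type conjectures*, Duke Math. J. 168 (2019).
* [LLLM] D. Le, B. V. Le Hung, B. Levin, S. Morra, *Local models for Galois deformation rings and applications*, Invent. Math. 231 (2023).
* [Pa] V. Paškūnas, *The image of Colmez's Montreal functor*, Publ. Math. IHÉS 118 (2013).
* [So] R. Sorgdrager, *Gelfand–Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units*, arXiv:2602.08856.
* [ST] P. Schneider, J. Teitelbaum, *Algebras of $p$-adic distributions and admissible representations*, Invent. Math. 153 (2003).
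* [Ve] O. Venjakob, *On the structure theory of the Iwasawa algebra of a $p$-adic Lie group*, J. Eur. Math. Soc. 4 (2002).
* [ZH] J. Zhao, Y. Hu, *Ramified tori and Gelfand–Kirillov dimension of mod $p$ representations*, arXiv:2611.04350.
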